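\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\title{Global rigidity of boundary actions\\ of hyperbolic reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\HH{\mathbb{H}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\def\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We extend Ghys's global rigidity theorem for Fuchsian groups to a class of
cocompact reflection groups of $\HH^n$, $n\geq 3$, which contains all the
right-angled ones. Every smooth action topologically conjugate to the
boundary action is smoothly conjugate to it. No closeness, hyperbolicity
or invariant structure is assumed. For right-angled groups, the smooth
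conjugacy class of the boundary action is open and closed in the
$C^0$-topology.
\end{abstract}

\section{Introduction}

A cocompact lattice $\Gamma$ in the isometry group of $\HH^n$ acts on the
sphere $\partial\HH^n$ by M\"obius transformations. We call this the
\emph{standard action}. It is the holonomy of the weak stable foliation of
the geodesic flow, that is, of the orbit foliation of the Borel subgroup.

For $n=2$ the rigidity theory of these objects is global. Ghys \cite{Gh}
proved that a smooth action of a surface group on the circle with maximal
Euler number is smoothly conjugate to a Fuchsian action. His theorem
refines a topological one of Matsumoto \cite{Ma}, and it underlies Asaoka's
classification of locally free actions of the affine group \cite{As2}.

For $n\geq3$, work has concentrated on perturbations. Sullivan \cite{Su}
proved that $C^1$-small perturbations of the standard action are
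topologically conjugate to it, and Bowden and Mann \cite{BM} obtained a
semi-conjugacy for $C^0$-small ones. Asaoka \cite{As1} proved smooth local
rigidity of the action of the Borel subgroup of $SO_+(n,1)$. Smooth local
rigidity of the boundary action was studied by Yue \cite{Yu} and Kanai
\cite{Ka}; a gap in Kanai's proof is pointed out in \cite{As1}. For
quaternionic and octonionic lattices, Connell, Nguyen and Spatzier
\cite{CNS} treated perturbations that preserve a distribution. In higher
rank, local rigidity is due to Katok and Spatzier \cite{KS}. Gorodnik and
Spatzier \cite{GS} proved a global theorem there, assuming the existence of
a differentiable sink, and asked what happens for rank-one groups other
than $PSL(2,\RR)$.

In this paper we prove a global theorem for reflection groups. Let
$D\subset\HH^n$ be a compact Coxeter polytope and $\Gamma$ its reflection
group. The pointwise stabilizer of a two-dimensional face of $D$ is a finite
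Coxeter group. We call the face \emph{admissible} if this group has no
irreducible factor of type $A_k$ with $k\geq2$, and its centralizer in
$\Gamma$ has no non-zero homomorphism to $\RR$. We call $D$
\emph{admissible} if some family of admissible faces is connected through
edges and meets every facet of $D$. The following polytopes are admissible
(see Section~\ref{sec:coxeter}):
\begin{itemize}
\item all right-angled polytopes, and more generally those whose dihedral
angles are all of the form $\pi/2k$;
\item all polyhedra in $\HH^3$ with no cycle of faces in which consecutive
faces meet at angles of the form $\pi/(2k+1)$;
\item the five compact Coxeter simplices in $\HH^4$, and the truncated
simplex $[5,3,3,3,3]$ in $\HH^5$.
\end{itemize}

\begin{thm}\label{thm:main}
Let $\Gamma$ be the reflection group of an admissible compact Coxeter
polytope in $\HH^n$, $n\geq3$, and let $\rho$ be a $C^\infty$ action of
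$\Gamma$ on a manifold $S$. If a homeomorphism $f:\partial\HH^n\to S$
conjugates the standard action to $\rho$, then $f$ is a $C^\infty$
diffeomorphism.
\end{thm}

The same conclusion follows for every lattice containing $\Gamma$.

For right-angled groups, topological conjugacy can be replaced by a finite
combinatorial condition. It plays the role of the maximality of the Euler
number. A \emph{reflection} of the sphere $S^d$, $d\geq2$, is a $C^\infty$
involution whose fixed set is a hypersurface. This hypersurface cuts $S^d$
into two open \emph{halves}, which the reflection exchanges. Let $L$ be a
flag triangulation of $S^d$ with vertex set $I$, in which every $4$-cycle
has a diagonal. For example, $L$ may be dual to a compact right-angled
polytope in $\HH^{d+1}$. Put
\[
\Gamma_L=\langle r_i\ (i\in I)\mid r_i^2=1,\ r_ir_j=r_jr_i
\text{ if $i,j$ are adjacent}\rangle .
\]
A $C^\infty$ action $\rho$ of $\Gamma_L$ on $S^d$ is a \emph{pattern} if
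each $\rho(r_i)$ is a reflection and has a half $H_i$ such that, for
$i\ne j$,
\begin{equation}\label{eqn:pattern}
\rho(r_i)H_j=H_j\ \text{ if $i,j$ are adjacent},\qquad
H_i\cap H_j=\emptyset\ \text{ otherwise}.
\end{equation}

\begin{thm}\label{thm:pattern}
Let $d\geq2$. If $\Gamma_L$ has a pattern $\rho$, then $L$ is dual to a
compact right-angled polytope in $\HH^{d+1}$, and $\rho$ is
$C^\infty$-conjugate to the standard action of its reflection group.
\end{thm}

For example, smooth reflections of $S^2$ arranged like the twelve
inversions of the right-angled dodecahedron are simultaneously smoothly
conjugate to those inversions.

\begin{cor}\label{cor:component}
Let $\Gamma$ be the reflection group of a compact right-angled polytope in
$\HH^n$, $n\geq3$.
\begin{enumerate}
\item The $C^\infty$-conjugacy class of the standard action is open and
closed in $\Hom(\Gamma,\Diff^\infty(S^{n-1}))$ for the topology of uniform
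convergence on generators.
\item Consider the $\Gamma$-invariant $C^\infty$ foliations of $T^1\HH^n$
that are complementary to the fibers, with the $C^0$-topology on tangent
planes. Those equivariantly diffeomorphic to the weak stable foliation
include a neighborhood of it and its whole connected component.
\end{enumerate}
\end{cor}

The proof uses the circles fixed by the stabilizers of two-dimensional
faces. They are smooth for any smooth action, and Ghys's theorem applies on
each of them. Comparing three circles at a time shows that the normal and
tangential rates of contraction agree. A cohomology computation then
identifies the action of the group of a face with an algebraic model, first
formally along the circle and then on the whole sphere. The resulting
conformal structures coincide, because adjacent faces share a loxodromic
element. Formal conjugacy followed by contraction is Sternberg's scheme
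\cite{St}; see \cite{Ok} for its use with solvable groups acting on
rank-one boundaries.

Torsion is essential to this method, since it supplies the smooth circles.
We do not settle the global problem for torsion-free lattices, or for
polytopes that are not admissible.

\section{Preliminaries}

\subsection{Coxeter groups}\label{sec:coxeter}
We refer to \cite{Da,Vi} for standard facts. Let $\Gamma$ be a Coxeter
group with generators $r_i$, $i\in I$. For $J\subset I$, let $\Gamma_J$ be
the subgroup generated by $\{r_i\}_{i\in J}$ and let $Z_J$ be its
centralizer. The \emph{nerve} $L$ is the simplicial complex of those $J$
for which $\Gamma_J$ is finite. In both theorems $L$ triangulates $S^d$,
where $d=n-1\geq2$.

As for a polytope, we call $J\in L$ a \emph{face}, an \emph{edge} or a
\emph{corner} when $|J|$ is $d-1$, $d$ or $d+1$, respectively. We write
$J+b$ and $J-c$ for adding and removing an element, and we put
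$\lk J=\{b\notin J\mid J+b\in L\}$. The link of a face is a cycle, and the
link of an edge has two elements. In the setting of
Theorem~\ref{thm:pattern}, the link of a face $J$ has length at least five
and $Z_J=\Gamma_J\times\Gamma_{\lk J}$. Hence all faces are admissible in
that setting.

For $J\in L$, let $V_J=V_1\oplus\dots\oplus V_m$ be the geometric
representation of $\Gamma_J$, split according to the irreducible factors.
A linear map commuting with $\Gamma_J$ is scalar on each $V_j$. For
$c\in J$, the $(-1)$-eigenline of $r_c$ and the line fixed by
$\Gamma_{J-c}$ lie in the same summand.

\begin{lemma}\label{lemma:quadratic}
Suppose that $\Gamma_J$ has no factor $A_k$ with $k\geq2$. Then every
invariant quadratic form on $V_J$ is of the form $\sum_j\eps_j|y_j|^2$,
where $y_j\in V_j$, and every equivariant homogeneous quadratic map
$V_J\to V_J$ is zero.
\end{lemma}
\begin{proof}
The first assertion follows from the description of the commutant. The
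equivariant polynomial maps are generated over the invariants by the
gradients of the basic invariants \cite{So}. There is no invariant of
degree one, and among irreducible finite Coxeter groups only the $A_k$ with
$k\geq2$ have a basic invariant of degree three.
\end{proof}

Let us verify the examples of the introduction. Let $J$ be a face of $D$.
Suppose that for every $b\in\lk J$, the irreducible factor of
$\Gamma_{J+b}$ containing $b$ has non-trivial center. The central
involution lies in $Z_J$, and it acts on the plane of the face as the
reflection in the edge $J+b$. These involutions generate a group acting
cocompactly on the plane, hence of finite index in $Z_J$. Therefore
$\Hom(Z_J,\RR)=0$.

This criterion applies to all faces when the angles are $\pi/2k$. It
applies to a face of type $I_2(5)$ or $B_2$ in each of the five simplices,
and to the face of type $H_3$ in the truncated simplex. In these six cases
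the one face meets all facets. In the second example, the centralizer of
each generator is generated by reflections, by Brink's theorem \cite{Bri}.

\subsection{Finite group actions}
The fixed set of a smooth action of a finite group is a submanifold, and
the action is linear near each fixed point. We use two facts of Smith
theory \cite[Chapter III]{Bre} on smooth involutions of closed manifolds.
The fixed set in a mod $2$ homology sphere is a mod $2$ homology sphere,
possibly empty. An equivariant map inducing an isomorphism in mod $2$
homology also induces one between the fixed sets.

\subsection{Fuchsian groups}\label{sec:fuchsian}

\begin{thm}[Ghys \cite{Gh}]\label{thm:Ghys}
Let $\Lambda$ be the fundamental group of a closed oriented surface of
genus $g\geq2$. An orientation-preserving $C^\infty$ action of $\Lambda$ on
the circle with Euler number $\pm(2g-2)$ is $C^\infty$-conjugate to the
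action of a cocompact Fuchsian group.
\end{thm}

Put $q(u)=u_1^2+u_2^2-u_0^2$ and $G=SO_+(2,1)$. We identify
$C=\RR/2\pi\mathbb Z$ with the circle of future null rays through
$(u_1,u_2,u_0)=(\cos x,\sin x,1)$. The derivative of $\gamma\in G$ in this
coordinate is denoted by $\gamma'$. Fix a torsion-free cocompact lattice
$\Lambda\subset G$.

For $\xi\in C$, let $a_\xi^t$ be the unit speed translation along the
geodesic through $(0,0,1)$ and $\xi$, with repelling point $\xi$. A
sequence $(\gamma_n)$ in $\Lambda$ is \emph{adapted to $\xi$} if
$\gamma_na_\xi^{-n}$ stays in a compact subset of $G$. By cocompactness,
every $\xi$ has an adapted sequence, and one compact set serves for all
$\xi$. The following properties are immediate, with constants depending
only on the compact sets.
\begin{itemize}
\item The elements $\gamma_{n+1}\gamma_n^{-1}$ lie in a finite set. In
particular, $\gamma_n$ has word length $O(n)$.
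\item If $(\delta_n)$ is adapted to $\eta$ and $|\xi-\eta|\leq e^{-n}$,
then $\delta_n\gamma_n^{-1}$ lies in a fixed finite set.
\item On compact subsets of $C\setminus\{\xi\}$, each derivative of
$\gamma_n$ of positive order is $O(e^{-n})$, locally uniformly in $\xi$.
\end{itemize}
Moreover, if $(\gamma_n)$ is adapted to $\gamma\xi$ for some
$\gamma\in\Lambda$, then $(\gamma_n\gamma)$ is adapted to $\xi$.

Let $\Omega^k$ be the space of $C^\infty$ sections of $(T^*C)^{\otimes k}$.
A \emph{cocycle} is a map $u:\Lambda\to\Omega^k$ such that
$u_{\gamma\delta}=\delta^*u_\gamma+u_\delta$. The next lemma is essentially
known. Its last part is due to Matsumoto and Mitsumatsu \cite{MM}, and the
limit argument is of the kind used in \cite{Gh}. We include a proof.

\begin{lemma}\label{lemma:cohomology}
Let $u$ be a cocycle in $\Omega^k$.
\begin{enumerate}
\item If $k\geq2$, then $u$ is a coboundary.
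\item If $k=1$, then $u$ is cohomologous to a multiple of
$d\log\gamma'$.
\item If $k=0$, then $u$ is cohomologous to $s\log\gamma'+\chi(\gamma)$
for some $s\in\RR$ and $\chi\in\Hom(\Lambda,\RR)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k\geq1$ and let $(\gamma_n)$ be adapted to $\xi$. For $g$ in a finite
set, $u_{g\gamma_n}-u_{\gamma_n}=\gamma_n^*u_g$ is $O(e^{-kn})$ with all
derivatives on compact subsets of $C\setminus\{\xi\}$. Hence
$\sigma_\xi=\lim u_{\gamma_n}$ exists, is smooth on $C\setminus\{\xi\}$,
and does not depend on the sequence. We also obtain
\[
\sigma_\xi=\gamma^*\sigma_{\gamma\xi}+u_\gamma,\qquad
|\sigma_\xi(x)-\sigma_\eta(x)|=O(|\xi-\eta|^k),
\]
where the estimate is locally uniform for $x\neq\xi$. If $\sigma_\xi(x)$ is
independent of $\xi\in C\setminus\{x\}$, then it defines
$\sigma\in\Omega^k$ with $u_\gamma=\sigma-\gamma^*\sigma$. This proves (1).

If $k=1$, then $\sigma_\xi(x)$ is locally Lipschitz in $\xi$. Its
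derivative in $\xi$ is a $\Lambda$-invariant measurable two-form on the
space of pairs of distinct points. By ergodicity of the geodesic flow, it
is a constant multiple of the $G$-invariant form. For the cocycle
$d\log\gamma'$ we have $\sigma_\xi=-2\,d_x\log|\sin((x-\xi)/2)|$, and the
constant is not zero. After subtracting a multiple of this cocycle,
$\sigma_\xi$ is independent of $\xi$. This proves (2).

If $k=0$, then (2) gives
$du_\gamma=s\,d\log\gamma'+\gamma^*\omega-\omega$ with
$\omega=m\,dx+d\varphi$ and $m\in\RR$. Choosing lifts $\tilde\gamma$ to
$\RR$, we get constants $\chi(\gamma)$ such that
\[
u_\gamma-s\log\gamma'-(\varphi\circ\gamma-\varphi)
=m(\tilde\gamma(x)-x)+\chi(\gamma).
\]
The cocycle identity says that $m$ times the Euler class vanishes in
$H^2(\Lambda,\RR)$. So $m=0$, and $\chi$ is a homomorphism.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:pattern}}

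We prove the two theorems together. In the second one we put $S=S^d$ and
$\Gamma=\Gamma_L$. Let $S_J$ be the fixed set of $\rho(\Gamma_J)$.

\subsection{The fixed circles}

\begin{prop}\label{prop:circles}
Under the hypotheses of either theorem, the following hold.
\begin{enumerate}
\item[(A1)] For $J\in L$, the submanifold $S_J$ has codimension $|J|$, and
$\Gamma_J$ acts on its normal spaces by the geometric representation. It is
a circle for a face, a pair of points for an edge, and empty for a corner.
Each hypersurface $S_{\{c\}}$ separates $S$.
\item[(A2)] For each face $J$, the group $Z_J$ has a normal subgroup
$\Lambda_J$ of finite index that preserves the sides of $S_{\{c\}}$ for all
$c\in J$. It is a closed surface group, and its action on $S_J$ is
$C^\infty$-conjugate to a cocompact Fuchsian action.
\item[(A3)] For each edge $K$, there are $\gamma_K\in Z_K$ and a labeling
$S_K=\{\xi^+,\xi^-\}$ such that, for every face $J\subset K$, the element
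$\gamma_K$ belongs to $\Lambda_J$ and has attracting point $\xi^+$ and
repelling point $\xi^-$ on $S_J$.
\item[(A4)] For each face $J$ and $c\in J$, there are $b\in\lk J$, a point
$p\in S_{J+b-c}\setminus S_J$, and an open subset $O$ of the surface
$S_{J-c}$ with $p\in\overline O$, such that $\rho(\gamma)O$ meets $O$ for
only finitely many $\gamma\in\Lambda_J$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof in the setting of Theorem \ref{thm:main}]
The submanifold $S_J$ is homeomorphic to $S^{d-|J|}$. Near one of its
points, $\Gamma_J$ acts as a linear reflection group. The $r_c$, $c\in J$,
are the reflections in the walls of one chamber, since this is a
topological property. This gives (A1).

The centralizer $Z_J$ acts cocompactly on the subspace of $\HH^n$ fixed by
$\Gamma_J$. For a face, choose a torsion-free normal subgroup $\Lambda_J$
of finite index preserving the orientation of this plane and the sides of
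the mirrors. The Euler number is a topological invariant, so
Theorem~\ref{thm:Ghys} gives (A2). For (A3), take a power of an element of
$Z_K$ that translates along the line fixed by $\Gamma_K$. Finally,
$\Lambda_J$ acts properly on the complement of its limit set $S_J$. So in
(A4) we may take any $b$ and $p$, and a small neighborhood $O$ of $p$.
\end{proof}

\begin{proof}[Proof in the setting of Theorem \ref{thm:pattern}]
We omit $\rho$ from the notation.

(A1) Let $i,j$ be adjacent. At a common fixed point, the $(-1)$-eigenlines
of $Dr_i$ and $Dr_j$ are distinct, because $r_iH_j=H_j$. Since the two maps
commute, the lines are orthogonal for an invariant metric. This gives the
codimension and the normal representation. Suppose that $S_J$ is a mod $2$
homology sphere of dimension $d-|J|\geq1$, and let $i\in\lk J$. Then $S_J$
is connected, is invariant under $r_i$, and is not contained in
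$\Fix r_i$. So it meets both halves, and hence it meets $\Fix r_i$. By
Smith theory, $S_{J+i}$ is a mod $2$ homology sphere of dimension
$d-|J|-1$. Induction proves (A1).

(A2) Number the cycle $\lk J$ as $1,\dots,k$, and put $A_i=H_i\cap S_J$.
This is an open arc, and $r_{i\pm1}$ preserves it and exchanges its
endpoints. So each of $A_{i-1}$ and $A_{i+1}$ contains exactly one endpoint
of $A_i$. These endpoints differ, since $A_{i-1}\cap A_{i+1}=\emptyset$.
Thus, for a suitable orientation, the arcs have lifts
$(a_i,b_i)\subset\RR$ with
\[
a_i<a_{i+1}<b_i<b_{i+1},\qquad a_{k+1}=a_1+w,
\]
where the circle is $\RR/\mathbb Z$ and $w$ is a positive integer. If
$w\geq2$, then $A_1$ is covered by the other arcs. It is then contained in
one of the disjoint arcs $A_2$, $A_k$, which contradicts
$r_2A_1=r_kA_1=A_1$. So $w=1$.

Let $\tilde r_i$ be the lift of $r_i$ fixing $a_i$, let $\tau(x)=x+1$, and
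put $\tilde t_i=\tilde r_{i+1}\tilde r_i$. Then $\tilde t_i(a_i)=b_i$, and
$\tilde r_{k+1}=\tau\tilde r_1\tau^{-1}=\tau^2\tilde r_1$. Hence
\[
\tilde t_i^{\,2}=\tau,\qquad \tilde t_k\cdots\tilde t_1=\tau^2 .
\]
The orientation-preserving subgroup of $\Gamma_{\lk J}$ is
$\langle t_1,\dots,t_k\mid t_i^2=t_k\cdots t_1=1\rangle$, so these
relations determine its Euler class. The same relations hold for the
reflection group of a right-angled hyperbolic $k$-gon, which exists as
$k\geq5$. Therefore an orientation-preserving torsion-free normal subgroup
$\Lambda_J\subset\Gamma_{\lk J}$ of finite index has maximal Euler number.
Theorem~\ref{thm:Ghys} gives (A2).

(A3) Let $\lk K=\{i,j\}$. The vertices $i,j$ are not adjacent, and both
reflections exchange the two points of $S_K$. So we can label these points
with $\xi^+\in H_i$ and $\xi^-\in H_j$. By (\ref{eqn:pattern}),
$r_ir_jH_i\subset H_i$. Let $\gamma_K$ be a positive power of $r_ir_j$
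lying in all the $\Lambda_J$ with $J\subset K$. By (A2) it is hyperbolic on
$S_J$, with fixed points $\xi^\pm$. Since $\xi^-\notin\overline{H_i}$, the
attracting one is $\xi^+$.

(A4) Put $O=S_{J-c}\setminus\bigcup_{i\in\lk J}\overline{H_i}$. We claim
that $gO\subset r_iH_i$ whenever $i\in\lk J$, $g\in\Gamma_{\lk J}$, and
$r_ig$ is longer than $g$. This is clear for $g=1$. Otherwise write
$g=r_jg_1$ with $g_1$ shorter, and use induction. If $i,j$ are not
adjacent, then $gO\subset H_j\subset r_iH_i$. If they are adjacent, then
$r_ig_1$ is longer than $g_1$, and $gO\subset r_jr_iH_i=r_iH_i$. The claim
shows that $gO\cap O=\emptyset$ for all $g\neq1$.

Take adjacent $b,b'\in\lk J$ and a point $p\in S_{J+b+b'-c}$. Then
$p\notin S_J$ by (A1). The mirrors of $r_b$ and $r_{b'}$ cross transversely
at $p$ in $S_{J-c}$. So it suffices to show that $p\notin\overline{H_i}$
for every other $i\in\lk J$. Such an $i$ is non-adjacent to one of $b,b'$,
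say to $b$. Hence $p\notin H_i$. Suppose that $p\in\Fix r_i$. If $i$ is not
adjacent to $b'$ either, then near $p$ the smooth domain $H_i$ lies in the
quadrant outside $H_b\cup H_{b'}$, which is impossible. If $i$ is adjacent
to $b'$, then the edge $K=J+b'$ has link $\{b,i\}$. So $\gamma_K$ fixes
$p\in S_{K-c}\setminus S_K$, contrary to (A3).
\end{proof}

\subsection{The normal derivatives}

Let $J$ be a face. We identify $S_J$ with $C$, and $\Lambda_J$ with a
lattice of $G$, by (A2). For $c\in J$, let $N_c$ be the line bundle over
$C$ formed by the $(-1)$-eigenspaces of $D\rho(r_c)$. It is trivial by
(A1), and $Z_J$ preserves it. In a smooth trivialization, $\Lambda_J$ acts
on $N_c$ by positive multipliers, whose logarithms form a cocycle in
$\Omega^0$. By Lemma~\ref{lemma:cohomology}, we can choose the
trivialization so that the multiplier of $\gamma$ is
\begin{equation}\label{eqn:normal}
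e^{\chi_{J,c}(\gamma)}\,(\gamma')^{s_J(c)},\qquad
s_J(c)\in\RR,\quad \chi_{J,c}\in\Hom(\Lambda_J,\RR).
\end{equation}

\begin{lemma}\label{lemma:normal}
We have $s_J(c)=1$ for every face $J$ and every $c\in J$. If $J$ is
admissible, then $\chi_{J,c}=0$.
\end{lemma}
\begin{proof}
Let $K$ be an edge. At $\xi^\pm\in S_K$, the derivative of
$\rho(\gamma_K)$ commutes with $\Gamma_K$, so it is scalar on each summand
of $V_K$. For $c\in K$, let $\lambda^\pm(c)$ be its eigenvalue on the
$(-1)$-eigenline of $r_c$, and put
\[
\mu_K(c)=\log|\lambda^-(c)|-\log|\lambda^+(c)| .
\]
Let $b\in K$ and $J=K-b$, and let $\ell>0$ be the translation length of
$\gamma_K\in\Lambda_J\subset G$. The tangent line of $S_J$ lies in the same
summand as the $(-1)$-eigenline of $r_b$. Hence $\mu_K(b)=2\ell$ by (A3).
For $c\in J$, (\ref{eqn:normal}) gives $\mu_K(c)=2s_J(c)\ell$. So $\mu_K$
is positive, and
\begin{equation}\label{eqn:ratio}
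s_{K-b}(c)=\mu_K(c)/\mu_K(b).
\end{equation}

Fix a corner $T$. For distinct $a,b,c\in T$, put
$t(a,b,c)=\log s_{T-a-b}(c)$. This is symmetric in $(a,b)$ by definition.
It is antisymmetric in $(b,c)$ by (\ref{eqn:ratio}) with $K=T-a$. Hence
\begin{align*}
t(a,b,c)&=t(b,a,c)=-t(b,c,a)=-t(c,b,a)\\
&=t(c,a,b)=t(a,c,b)=-t(a,b,c),
\end{align*}
and $t=0$. Every face lies in a corner, so the first assertion follows.

For $\gamma\in\Lambda_J\setminus\{1\}$, the number $2\chi_{J,c}(\gamma)$ is
the sum of the logarithms of the multipliers on $N_c$ at the two fixed
points of $\gamma$ in $C$. Hence $\chi_{J,c}$ is invariant under
conjugation by $Z_J$. Since $\Lambda_J$ is normal of finite index,
$\chi_{J,c}$ extends to a homomorphism $Z_J\to\RR$. This vanishes if $J$ is
admissible.
\end{proof}

\subsection{The action of the group of a face}

In this subsection we fix an admissible face $J$, and we write
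$\Lambda=\Lambda_J$, $F=\Gamma_J$ and $V=V_J=\bigoplus_jV_j$. For a
quadratic form $\eps(y)=\sum_j\eps_j|y_j|^2$ on $V$, consider the rays
$[u:y]$ in $\RR^3\oplus V$ with $q(u)+\eps(y)=0$. For $\xi\in C$, regarded
as a future null vector, let $M_\xi$ be the set of those rays with
$\langle u,\xi\rangle<0$. Our model is the $d$-dimensional manifold
\[
M_\eps=\bigcup_{\xi\in C}M_\xi ,
\]
on which $G$ acts through $u$ and $F$ acts through $y$. The fixed set of
$F$ is the circle $C=\{y=0\}$. We record three properties.

First, for each $z\in M_\eps$, the set $\{\xi\mid z\in M_\xi\}$ is an open
arc or the whole circle. In particular, it is connected.

Second, let $\xi^*$ be the null vector opposite to $\xi$ with
$\langle\xi,\xi^*\rangle=-1$, and let $e$ be a unit vector orthogonal to
both. Then
\[
(x,y)\longmapsto
\bigl[\tfrac12(x^2+\eps(y))\,\xi+\xi^*+xe\ :\ y\bigr]
\]
identifies $\RR\times V$ with $M_\xi$, and $a_\xi^t$ becomes multiplication
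by $e^{-t}$. So if $(\gamma_n)$ is adapted to $\xi$, then on compact
subsets of $M_\xi$ the maps $\gamma_n$ take values within $O(e^{-n})$ of
$C$ and have bounded derivatives of each order. These bounds are locally
uniform in $\xi$.

Third, near $C$ we use the coordinates $(x,y)\in C\times V$ given by
$u_0=1$ and $(u_1,u_2)=\sqrt{1-\eps(y)}\,(\cos x,\sin x)$. In them,
\begin{equation}\label{eqn:model}
\gamma(x,y)=\bigl(\gamma(x)-\tfrac12\eps(y)\gamma''(x),\ \gamma'(x)y\bigr)
+O(|y|^3).
\end{equation}
Indeed, the first component of $\gamma(x,y)$ depends on $y$ only through
$\eps(y)$, so it suffices to consider $V=\RR$ and $\eps(y)=y^2$. In that
case $x+i\operatorname{artanh}y$ is a conformal coordinate on the round
sphere, and $\gamma$ is holomorphic in it.

If all $\eps_j$ are positive, then $M_\eps$ is the round sphere $S^d$, and
$G\times F$ acts by M\"obius transformations.

\begin{lemma}\label{lemma:formal}
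There are $\eps$ and an $F$-equivariant $C^\infty$ diffeomorphism $\hat h$
between neighborhoods of $C$ in $M_\eps$ and in $S$, equal to the identity
on $C$, such that $\rho(\gamma)\circ\hat h$ and $\hat h\circ\gamma$ have
the same infinite jet along $C$ for every $\gamma\in\Lambda$.
\end{lemma}
\begin{proof}
The action of $F$ splits $TS|_C$ into $TC$ and a normal bundle, and
$\Lambda$ preserves this splitting. It acts by scalars on each irreducible
summand of the normal bundle. By Lemma~\ref{lemma:normal}, there are
$F$-equivariant tubular coordinates $(x,y)\in C\times V$ on $S$ in which
\[
\rho(\gamma)(x,y)=(\gamma(x),\gamma'(x)y)+O(|y|^2).
\]
So $\rho$ agrees with every model to first order in $y$.

Suppose that, in some such coordinates, $\rho$ agrees with a model to order
$k\geq1$. Then
\[
\gamma^{-1}\circ\rho(\gamma)=\mathrm{id}+u_\gamma+O(|y|^{k+2}),
\]
where $u_\gamma$ is a smooth function from $C$ to the finite-dimensional
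space $E_k$ of $F$-equivariant homogeneous polynomial maps
$V\to\RR\oplus V$ of degree $k+1$. Conjugation by $\delta\in\Lambda$ acts
on such terms through its derivative along $C$, which is the scalar
$\delta'$. Thus it sends $u$ to $(\delta')^k\,u\circ\delta$. It follows
that $u$ is a cocycle in $\Omega^k\otimes E_k$, with trivial action on
$E_k$. A change of coordinates $\mathrm{id}+w$, with
$w\in\Omega^k\otimes E_k$, changes $u$ by the corresponding coboundary.

Take $k=1$ and the model with $\eps=0$. By Lemma~\ref{lemma:quadratic},
$E_1$ is spanned by the maps $(|y_j|^2,0)$. By
Lemma~\ref{lemma:cohomology}(2), after a change of coordinates we have
\[
u_\gamma=\Bigl(-\tfrac12\eps(y)\,\gamma''/\gamma',\ 0\Bigr)
\]
for some $\eps$. By (\ref{eqn:model}), $\rho$ now agrees with $M_\eps$ to
second order. For $k\geq2$, Lemma~\ref{lemma:cohomology}(1) removes the
discrepancy at each step. The changes of coordinates converge as formal
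series in $y$. Borel's lemma and averaging over $F$ give $\hat h$.
\end{proof}

\begin{prop}\label{prop:extension}
There is a $\Lambda\times F$-equivariant $C^\infty$ local diffeomorphism
$h:M_\eps\to S$ that is the identity on $C$.
\end{prop}
\begin{proof}
For $\gamma\in\Lambda$, put
$h_\gamma=\rho(\gamma)^{-1}\circ\hat h\circ\gamma$ where this is defined.
These maps are $F$-equivariant, and they all have the same infinite jet
along $C$. Embed $S$ in a Euclidean space, and extend the maps
$\rho(\gamma)$ to a tubular neighborhood by composing with its retraction.

Let $(\gamma_n)$ be adapted to $\xi$, let $B\subset M_\xi$ be compact, and
let $g$ range over a finite subset of $\Lambda$. For large $n$ we have, on
$B$,
\[
h_{g\gamma_n}=\rho(\gamma_n)^{-1}\circ h_g\circ\gamma_n,\qquad
h_{\gamma_n}=\rho(\gamma_n)^{-1}\circ\hat h\circ\gamma_n .
\]
Fix $r$. The difference $h_g-\hat h$ is flat along $C$, so on the
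$O(e^{-n})$-neighborhood of $C$ its $C^r$ norm is $O(e^{-mn})$ for every
$m$. Since $\gamma_n$ has word length $O(n)$, the $C^{r+1}$ norm of
$\rho(\gamma_n)^{-1}$ is $O(e^{An})$ for some $A=A(r)$. Taking $m=A+2$, we
obtain
\begin{equation}\label{eqn:cauchy}
\|h_{g\gamma_n}-h_{\gamma_n}\|_{C^r(B)}=O(e^{-2n}),
\end{equation}
locally uniformly in $\xi$.

Applying (\ref{eqn:cauchy}) with $g=\gamma_{n+1}\gamma_n^{-1}$ shows that
$h_{\gamma_n}$ converges in the $C^\infty$-topology on $M_\xi$ to a map
$h^\xi$. Let $(\delta_n)$ be adapted to $\eta$. Applying (\ref{eqn:cauchy})
with $g=\delta_n\gamma_n^{-1}$, for $|\xi-\eta|\leq e^{-n}$, shows that
$h^\xi$ does not depend on the sequence, and that
\[
|h^\xi(z)-h^\eta(z)|=O(|\xi-\eta|^2)
\]
locally uniformly. So $h^\xi(z)$ is constant on the connected set
$\{\xi\mid z\in M_\xi\}$. Its value defines a $C^\infty$ map
$h:M_\eps\to S$.

If $(\gamma_n)$ is adapted to $\gamma\xi$, then $(\gamma_n\gamma)$ is
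adapted to $\xi$, and
$h_{\gamma_n\gamma}=\rho(\gamma)^{-1}\circ h_{\gamma_n}\circ\gamma$. Hence
$h$ is equivariant. It has the same jet as $\hat h$ along $C$, so it is a
local diffeomorphism near $C$. Every $\Lambda$-orbit in $M_\eps$
accumulates on $C$. So $h$ is a local diffeomorphism everywhere.
\end{proof}

\begin{prop}\label{prop:round}
All $\eps_j$ are positive, and $h$ is a diffeomorphism from the round
sphere onto $S$.
\end{prop}
\begin{proof}
Suppose that $\eps_j\leq0$, and take $c\in J$ in the $j$-th irreducible
factor. The fixed set of $\Gamma_{J-c}$ in $M_\eps$ is a surface $\Sigma$,
on which $y$ is a multiple of a fixed unit vector of $V_j$. Normalizing
$|y|=1$, we identify each of the two components of $\Sigma\setminus C$ with
the hyperboloid $q(u)=-\eps_j>0$ or with the future light cone. In both
cases the component is a homogeneous space $G/Q$ with $Q$ closed and
non-compact. By the Poincar\'e recurrence theorem for the action of $Q$ on
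$\Lambda\backslash G$, every non-empty open set $U\subset\Sigma\setminus C$
meets $\gamma U$ for infinitely many $\gamma\in\Lambda$.

Let $b$, $p$ and $O$ be as in (A4), and put $K=J+b$. The point $p$ lies on
the circle $S_{K-c}$ and differs from $\xi^\pm$. By (A3),
$\rho(\gamma_K)^np$ converges to $\xi^+\in C$. Near $\xi^+$, the map $h$ is
an $F$-equivariant diffeomorphism. So
$\rho(\gamma_K)^np\in h(\Sigma\setminus C)$ for large $n$, and therefore
$p\in h(\Sigma\setminus C)$. The set $h(\Sigma\setminus C)$ is open in
$S_{J-c}$, so $U=h^{-1}(O)\cap(\Sigma\setminus C)$ is a non-empty open
subset of $\Sigma$. By (A4), it meets only finitely many of its translates.
This is a contradiction.

Thus $M_\eps$ is the round sphere. As it is compact, $h$ is a covering map.
Since $S$ is simply connected, $h$ is a diffeomorphism.
\end{proof}

\subsection{The invariant conformal structure}

For an admissible face $J$, let $\mathfrak c_J$ be the image under $h$ of
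the round conformal structure.

\begin{lemma}\label{lemma:unique}
Let $\gamma\in\Lambda_J\setminus\{1\}$. Then $\mathfrak c_J$ is the only
continuous conformal structure on $S$ invariant under $\rho(\gamma)$.
\end{lemma}
\begin{proof}
In a stereographic coordinate, $\rho(\gamma)$ is a contracting homothety of
$\RR^d$. An invariant conformal structure is continuous at the origin, so
it is given on $\RR^d$ by a constant positive definite matrix $B$. In the
inverted coordinate, it is given along the ray of a unit vector $v$ by
$R_vBR_v$, where $R_v$ is the reflection in $v^\perp$. These matrices have
the same determinant, so continuity at infinity forces them to be
independent of $v$. Hence $B$ commutes with all products $R_vR_w$, which
generate $SO(d)$. Since $d\geq2$, the matrix $B$ is scalar.
\end{proof}

Let $K$ be an edge containing the admissible face $J$. The group $\Gamma_K$
commutes with $\gamma_K\in\Lambda_J$, so it preserves $\mathfrak c_J$ by
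Lemma~\ref{lemma:unique}. Thus $\rho(r_i)$ preserves $\mathfrak c_J$
whenever $J\cup\{i\}\in L$, that is, whenever the facet $i$ meets the face
$J$. If $K$ contains another admissible face $J'$, then
$\gamma_K\in\Lambda_J\cap\Lambda_{J'}$, and the lemma gives
$\mathfrak c_J=\mathfrak c_{J'}$.

In Theorem~\ref{thm:main}, some family of admissible faces is connected
through edges and meets all facets. In Theorem~\ref{thm:pattern}, the
family of all faces has these properties, because $L$ is a connected
triangulated manifold. In both cases, one round conformal structure is
preserved by all generators. Hence, \emph{after a $C^\infty$ conjugacy,
$\rho$ is an action on $S^d$ by M\"obius transformations}. We assume this
from now on.

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
The action $\rho$ is faithful. It is proper and cocompact on triples of
distinct points, since the standard action is. So $\rho(\Gamma)$ is a
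cocompact lattice. By Mostow's theorem \cite{Mo}, a M\"obius transformation
$g$ conjugates the standard action to $\rho$. The homeomorphism $g^{-1}f$
commutes with the standard action, so it fixes the attracting points of all
loxodromic elements. These are dense, and hence $f=g$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:pattern}]
Now $\rho(r_i)$ is the reflection in a hyperplane
$P_i\subset\HH^{d+1}$. Let $D_i$ be the closed half-space bounded by $P_i$
on the side opposite to $H_i$, and put $D=\bigcap_iD_i$. If $i,j$ are
adjacent, then $P_i$ and $P_j$ are orthogonal. If they are not, then $P_i$
and $P_j$ are disjoint or equal. In the case of equality, $H_i$ and $H_j$
are opposite halves, so every neighbor of $i$ is a neighbor of $j$. Two
non-adjacent neighbors of $i$ then form with $i$ and $j$ a $4$-cycle
without diagonal, which is excluded. So $P_i$ lies in the interior of
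$D_j$.

For a corner $T$, the $d+1$ mutually orthogonal hyperplanes $P_i$,
$i\in T$, meet in a point $v_T$. Each $j\notin T$ is non-adjacent to some
element of $T$, so $v_T$ is interior to $D_j$. Thus $v_T$ is a simple
vertex of $D$. Every edge $K\subset T$ lies in exactly one other corner
$T'$, and the corresponding edge of $D$ is the segment $[v_T,v_{T'}]$.

In the projective model, $D$ is cut out by a pointed polyhedral cone. The
extreme rays of such a cone are connected through its two-dimensional
faces, so all of them are among the $v_T$. Therefore $D$ is compact. It is
a right-angled polytope dual to $L$, and $\rho$ is the standard action of
its reflection group.
\end{proof}

\section{Proof of Corollary \ref{cor:component}}

\begin{lemma}\label{lemma:stable}
Let $r$ be a $C^\infty$ diffeomorphism of $S^d$ with $r^2=\mathrm{id}$, and
let $\delta>0$. Suppose that $r'$ is another such map, sufficiently close
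to $r$ in the uniform distance. Then $r'$ is a reflection if and only if
$r$ is. In that case, each half of $r$ coincides with a half of $r'$
outside the $\delta$-neighborhood of $\Fix r$.
\end{lemma}
\begin{proof}
Take an $r$-invariant metric, and let $\varphi(x)$ be the midpoint of $x$
and $rr'x$. Then $\varphi\circ r'=r\circ\varphi$, and $\varphi$ is
homotopic to the identity. By Smith theory, $\Fix r'$ and $\Fix r$ are mod
$2$ homology spheres of the same dimension. This proves the first
assertion.

Suppose that $r$ is a reflection. We may assume that $\delta$ is small, so
that the complement of the $\delta$-neighborhood of $\Fix r$ has two
components. If $r'$ is close to $r$, then these components miss $\Fix r'$,
and $r'$ sends a point of one into the other. So they lie in opposite
halves of $r'$.
\end{proof}

Let $L$ be dual to the given polytope. The standard action is a pattern,
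and by Theorem~\ref{thm:pattern} and Mostow's theorem, the patterns are
exactly its $C^\infty$ conjugates. In particular, in every pattern the
halves $H_i$ and $H_j$ of non-adjacent vertices have disjoint closures. By
Lemma~\ref{lemma:stable}, the conditions (\ref{eqn:pattern}) therefore
persist under $C^0$-small perturbations. So the set of patterns is open.

Suppose that patterns $\rho_m$, with halves $H_i^m$, converge uniformly on
generators to a $C^\infty$ action $\rho$. By Lemma~\ref{lemma:stable}, each
$\rho(r_i)$ is a reflection. After passing to a subsequence, it has a half
$H_i$ such that, for each $\delta$, the sets $H_i^m$ and $H_i$ eventually
coincide outside the $\delta$-neighborhood of $\Fix\rho(r_i)$. A point of
$H_i\cap H_j$ lies in $H_i^m\cap H_j^m$ for large $m$, so $H_i$ and $H_j$
are disjoint when $i,j$ are not adjacent. If they are adjacent, then
$\rho(r_i)$ preserves or exchanges the halves of $\rho(r_j)$. It cannot
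exchange them, because $\rho_m(r_i)H_j^m=H_j^m$. Hence $\rho$ is a pattern.
This proves (1).

For (2), note that the fibers of $T^1\HH^n\to\HH^n$ are compact. So a
foliation as in the statement identifies $T^1\HH^n$ equivariantly with
$\HH^n\times S^{n-1}$, where the leaves are horizontal and $\Gamma$ acts on
the second factor by a $C^\infty$ holonomy action. By Gronwall's
inequality, this action depends continuously on the tangent planes, in the
$C^0$-topologies. The weak stable foliation gives the standard action, and
a smooth conjugacy of actions gives an equivariant diffeomorphism of
foliations. Thus (2) follows from (1).\qed

\end{document}
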